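\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{thm*}{Theorem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\frs}{\mathfrak{s}}
\newcommand{\spinc}{\mathrm{spin}^c}
\newcommand{\vac}{x_{\mathrm{vac}}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title{Monopoles and open ruled surfaces of bounded geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

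\begin{abstract}
We prove an existence theorem for Seiberg-Witten monopoles and holomorphic curves on open symplectic 4-manifolds of bounded geometry, with no exactness or convexity assumption. As an application, we show that such a manifold is ruled as soon as it contains a smoothly embedded, homologically non-trivial sphere of non-negative square. It follows that for every open orientable surface $\Sigma$, the manifold $S^2\times\Sigma$ carries only one symplectic form of bounded geometry, up to diffeomorphism and scaling.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Monopoles and holomorphic curves}
Let $(M,\omega)$ be a symplectic 4-manifold which is \emph{open}, meaning connected, non-compact, and without boundary.

\begin{defn}\label{def_bounded}
An $\omega$-compatible almost complex structure $J$ is \emph{bounded} if the metric $g=\omega(\cdot,J\cdot)$ has the following properties:
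\begin{enumerate}
\item $g$ is complete and has positive injectivity radius;
\item for each $k\ge0$, the $k$-th covariant derivatives of $\omega$ and of the curvature tensor are bounded.
\end{enumerate}
We say that $(M,\omega)$ has \emph{bounded geometry} if a bounded $J$ exists.
\end{defn}

Examples include infinite covers of closed symplectic manifolds and completions of Liouville domains. The condition survives a blow-up, and any change of $\omega$ on a compact set.

We identify $H_2(M;\Z)$ with $H^2_c(M;\Z)$ and denote all pairings by a dot. Let $K=-c_1(M,\omega)$, and let $\frs_\omega$ be the canonical $\spinc$ structure. If a second symplectic form $\omega'$ agrees with $\omega$ outside a compact set, then $\frs_{\omega'}$ and $\frs_\omega$ are identified near infinity. Their difference is therefore a class in $H^2_c(M;\Z)$. Our analysis leads to the following statement about this class.

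\begin{thm}\label{thm_curves}
Let $(M,\omega)$ be an open symplectic 4-manifold and let $J$ be bounded. Suppose $\omega'$ is a symplectic form equal to $\omega$ outside a compact set, and let $e=\frs_{\omega'}-\frs_\omega$.
\begin{enumerate}
\item Either $e=0$ or $\omega\cdot e>0$.
\item There is a finite, possibly empty, sum $\Gamma=\sum m_iC_i$ of closed irreducible $J$-holomorphic curves with positive integer coefficients, such that $\Gamma\cdot y=e\cdot y$ for all $y\in H_2(M;\Z)$.
\end{enumerate}
\end{thm}

Theorem \ref{thm_curves} will be proved in Section \ref{sec_existence}. Its counterpart for closed manifolds with $b^+>1$ is due to Taubes \cite{T94,T96}. Kronheimer and Mrowka \cite{KM} developed Taubes' equations on manifolds with asymptotically flat symplectic ends. Zhang \cite{Z} treated ends of bounded geometry on which $\omega$ has a bounded primitive. In those settings, a pointed limit of $M$ at infinity carries no non-trivial solution of finite energy, so energy cannot escape.

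This fails in our setting, already for $S^2\times\R^2$, where a holomorphic sphere can move off to infinity. We allow the moduli spaces to be non-compact. In Section \ref{sec_trans} we construct a perturbation that is generic on all pointed limits of $M$ at once. A piece of a solution that escapes along a one-dimensional moduli space then has index zero and is rigid. On the other hand, a piece that travels to infinity continuously leaves uncountably many different solutions on a single limit of $M$. Hence no such escape takes place.

\subsection{Ruled surfaces}
We call a symplectic 4-manifold \emph{ruled} if it contains a symplectically embedded sphere of square zero. By McDuff \cite{McD}, a closed manifold with this property is a blow-up of a symplectic $S^2$-bundle over a surface. An open one with bounded geometry is still covered by holomorphic spheres (Lemma \ref{lem_fibres}).

A basic problem is to decide how much of the symplectic geometry is determined by the smooth manifold. For closed ruled manifolds the answer is known.

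\begin{thm*}[Taubes \cite{T96}, Li-Liu \cite{LL}, Lalonde-McDuff \cite{LM}, Liu \cite{Liu}, Li \cite{Li}]
A closed symplectic 4-manifold containing a smoothly embedded sphere of non-negative square and of infinite order in homology is $\mathbb{CP}^2$ or is ruled. On an $S^2$-bundle over a closed orientable surface, cohomologous symplectic forms are diffeomorphic.
\end{thm*}

For open manifolds some hypothesis at infinity is needed. For instance, $S^2\times\R^2$ embeds in $\R^4$, and so it carries exact symplectic forms. The uniqueness theorems that go back to Gromov \cite{Gr} and McDuff \cite{McD} prescribe a symplectic model at infinity, or assume that a symplectic sphere is given. Groman's obstructions to geometric boundedness \cite{Gro} also start from a known symplectic model. On the smooth side, Stein surfaces contain no homologically non-trivial sphere of square at least $-1$, because their compact subsets embed in minimal closed K\"ahler surfaces with $b^+>1$ \cite{LiM}. To our knowledge it has been open whether bounded geometry alone forces any open 4-manifold to have a unique symplectic structure, and in particular whether $S^2\times\R^2$ has an exotic one of this kind.

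In Section \ref{sec_app} we deduce the following results from the existence theorem.

\begin{thm}\label{thm_spheres}
Let $(M,\omega)$ be an open symplectic 4-manifold with bounded geometry. Let $S\subset M$ be a smoothly embedded sphere whose class in $H_2(M;\Z)$ is non-zero.
\begin{enumerate}
\item $S\cdot S\le0$.
\item If $S\cdot S=0$, then $(M,\omega)$ is ruled.
\item If $S\cdot S=-1$, then $(M,\omega)$ contains a symplectically embedded sphere of square $-1$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm_unique}
Let $\Sigma$ be an open orientable surface, possibly of infinite type. Every symplectic form with bounded geometry on $S^2\times\Sigma$ is diffeomorphic to a product of area forms for which every end of $\Sigma$ has infinite area. Consequently, any two such forms are diffeomorphic after one of them is multiplied by a positive constant.
\end{thm}

\begin{cor}\label{cor_kahler}
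Let $X$ be a complete K\"ahler surface with bounded curvature and positive injectivity radius. If $X$ is diffeomorphic to $S^2\times\Sigma$ for an open surface $\Sigma$, then $X$ is biholomorphic to the product of $\mathbb{CP}^1$ and a Riemann surface. For $\Sigma=\R^2$, the second factor is $\mathbb{C}$ or the unit disk.
\end{cor}

Theorem \ref{thm_unique} is special to spheres and to dimension four. Each of $T^2\times\R^2\cong T^*T^2$ and $S^2\times\R^4\cong T^*S^2\times\mathbb{C}$ carries both exact and non-exact forms with bounded geometry.

Two limitations should be noted. Definition \ref{def_bounded} is stronger than geometric boundedness in the sense of \cite{AL}, which asks for no bounds on derivatives. Also, our argument needs a compact sphere, so it does not settle the corresponding uniqueness problem for $\R^4$.

\section{The Seiberg-Witten equations}\label{sec_SW}
This section sets up the equations and their linear theory. Fix an open $(M,\omega)$ and a bounded $J$, and scale $\omega$ so that the injectivity radius exceeds $2$. The letters $z$ and $r_0\ge6$ denote constants depending only on the bounds in Definition \ref{def_bounded}, and we always take $r>r_0$. Constants called $C$ may also depend on $r$ and on other fixed data. The open ball of radius $R$ about $p$ is written $B_p(R)$.

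\subsection{Perturbed equations}
The positive spinor bundle of $\frs_\omega$ is $\mathbb{C}\oplus T^{0,2}M$. Let $u_0=(1,0)$, and let $A_0$ be the $\spinc$ connection for which $u_0$ is harmonic. For a $\spinc$ connection $A$, we write $F_A$ for half the curvature of the determinant line.

Let $L$ be a Hermitian line bundle. A configuration for $\frs_\omega\otimes L$ is a pair $x=(a,\psi)$, where $a$ is a unitary connection on $L$ and $\psi=(\alpha,\beta)$ is a section of $L\oplus(T^{0,2}M\otimes L)$. The associated $\spinc$ connection $A$ satisfies $F_A=F_{A_0}+F_a$ and $D_A\psi=\sqrt2(\db_a\alpha+\db_a^*\beta)$. Define an imaginary self-dual form $q(\psi)$ by
\[
\langle iq,\omega\rangle=1-|\alpha|^2+|\beta|^2,\qquad q^{0,2}=\bar\alpha\beta .
\]
Then
\begin{equation}\label{eq_q}
2|q|^2=(1-|\alpha|^2+|\beta|^2)^2+4|\alpha|^2|\beta|^2\ge(1-|\alpha|^2)^2+2|\beta|^2 .
\end{equation}
We have $q(\psi)=\tau(u_0)-\tau(\psi)$, where $\tau$ is a constant multiple of the usual quadratic map and $|\tau(\psi)|^2=|\psi|^4/2$.

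Fix a smooth function $b:\R\to[0,1]$ that is positive on $(-\infty,\frac12)$ and zero elsewhere. For an imaginary self-dual form $\eta$, put $\|\eta\|=\max_{k\le3}\|\nabla^k\eta\|_{L^\infty}$. Given $\eta$ with $\|\eta\|\le1$, consider the equations
\begin{equation}\label{SW}
D_A\psi=0,\qquad F_a^+=r\,q(\psi)+b(|\alpha|^2)\,\eta .
\end{equation}
For $\eta=0$ these are Taubes' equations. For every $\eta$, the trivial connection on the trivial bundle together with $\psi=u_0$ is a solution. We call it the \emph{vacuum} and denote it by $\vac$.

A \emph{modification} of \eqref{SW} consists of a compact set $\Omega$, a metric $g'$, and an imaginary $g'$-self-dual form $\mu$, such that $g'=g$ and $\mu=F_{A_0}^++r\tau(u_0)$ outside $\Omega$. The modified equations, taken with respect to $g'$, are
\begin{equation}\label{SWmod}
D_A\psi=0,\qquad F_A^++r\tau(\psi)=\mu+b(|\alpha|^2)\,\eta ,
\end{equation}
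where $\eta$ is required to vanish on $\Omega$. They agree with \eqref{SW} outside $\Omega$. Through the determinant line, $A$ still defines a connection $a$ on $L$ over all of $M$, with $F_a=F_A-F_{A_0}$. A family of modifications is \emph{bounded} if $\Omega$ is fixed, $g'$ lies in a $C^\infty$-compact set of metrics, and $\|\mu\|$ is bounded.

For $e\in H^2_c(M;\Z)$, take $L$ to be trivialized outside a compact set, with relative Chern class $e$. Let $\cC(e)$ be the space of locally $L^2_3$ configurations whose difference from $\vac$ is in $L^2_3$ near infinity. The gauge group consists of the maps $u:M\to S^1$ with $1-u\in L^2_4$. It acts freely, and the quotient is Hausdorff and second countable.

If $s$ is the scalar curvature, the Weitzenb\"ock formula gives, for a solution of \eqref{SWmod},
\begin{equation}\label{eq_weitz}
\tfrac12d^*d|\psi|^2+|\nabla_A\psi|^2+\tfrac s4|\psi|^2+r|\psi|^4\le\sqrt2\,|\mu+b\eta|\,|\psi|^2 .
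\end{equation}
For configurations in $\cC(e)$ we have $|\psi|\to1$ at infinity. The maximum principle therefore bounds $|\psi|$ uniformly over a bounded family of modifications. For \eqref{SW} it gives
\begin{equation}\label{eq_C0}
|\psi|^2\le1+z/r ,
\end{equation}
and this remains true if a form of pointwise norm at most $1$ is added to the curvature equation.

\subsection{An energy inequality}
Define the energy density by
\[
\cE=|\nabla_a\alpha|^2+|\nabla_a\beta|^2+r|q(\psi)|^2+r^{-1}|F_a|^2,
\]
and define $\cE^+$ in the same way with $F_a^+$ in place of $F_a$. The next lemma is a form of Taubes' identity; compare \cite[Section 3]{KM} and \cite[Section 4]{Z}.

\begin{lem}\label{lem_energy}
Every configuration in $\cC(e)$ satisfies
\begin{equation}\label{eq_energy}
\frac12\int_M\big(\cE^++r^{-1}|F_a^+|^2\big)\le\|D_A\psi\|_{L^2}^2+r^{-1}\|F_a^+-rq\|_{L^2}^2+2\pi\,\omega\cdot e .
\end{equation}
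Moreover, for $g$ and for every modified metric,
\begin{equation}\label{eq_FF}
\|F_a\|_{L^2}^2=2\|F_a^+\|_{L^2}^2-4\pi^2\,e\cdot e .
\end{equation}
\end{lem}

\begin{proof}
All terms are continuous on $\cC(e)$, so we may assume that $x=\vac$ outside a compact set. Then \eqref{eq_FF} is the Chern-Weil formula. Put $f=\langle iF_a,\omega\rangle$, so that $\int f=2\pi\,\omega\cdot e$. The almost K\"ahler identities (see \cite{Ko}) give
\begin{gather*}
2\int|\db_a\alpha|^2=\int\big(|\nabla_a\alpha|^2-f|\alpha|^2\big),\qquad
2\int|\db_a^*\beta|^2=\int\big(|\nabla_a\beta|^2+(f+\varkappa)|\beta|^2\big),\\
\db_a\db_a\alpha=F_a^{0,2}\alpha+\cN(\partial_a\alpha).
\end{gather*}
Here $\varkappa$ is a curvature term and $\cN$ is a multiple of the Nijenhuis tensor, and both are bounded by $z$. Pointwise we have
\[
r^{-1}|F_a^+-rq|^2=r^{-1}|F_a^+|^2+r|q|^2-f(1-|\alpha|^2+|\beta|^2)-4\re\langle F_a^{0,2}\alpha,\beta\rangle .
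\]
Hence the right-hand side of \eqref{eq_energy} equals
\[
\int\big(\cE^++\varkappa|\beta|^2+4\re\langle\cN(\partial_a\alpha),\beta\rangle\big).
\]
Since $|\beta|\le|q|$, the last two terms add up to at least $-\frac12(|\nabla_a\alpha|^2+r|q|^2)$ when $r_0$ is large.
\end{proof}

By \eqref{eq_q}, we have $|q|^2\ge\frac18$ wherever $|\alpha|^2\le\frac12$. The perturbation is therefore controlled by the energy:
\begin{equation}\label{eq_pert}
r^{-1}|b(|\alpha|^2)\eta|^2\le8r^{-2}\cE^+\le\tfrac14\cE^+ .
\end{equation}

\subsection{The linearized operator}
For a solution $x$, let $\cL_x$ be the linearization of the equations, combined with the gauge fixing operator $(\dot a,\dot\psi)\mapsto d^*\dot a-2ir\re\langle i\psi,\dot\psi\rangle$. On infinitesimal gauge transformations the latter becomes $d^*d+2r|\psi|^2$, up to sign. This operator is invertible, so the usual slice theorem holds. We call $x$ \emph{regular} if $\cL_x$ is surjective.

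\begin{lem}\label{lem_fredholm}
The operator $\cL_{\vac}:L^2_{k+1}\to L^2_k$ is invertible for $0\le k\le2$. For every solution $x\in\cC(e)$ of \eqref{SW} or \eqref{SWmod}, the operator $\cL_x$ is Fredholm. Its index is the even integer $\ind x=e\cdot e-K\cdot e$.
\end{lem}

\begin{proof}
Write $\dot a^{0,1}=\sqrt r\,w$, and let $P=\db^*+\db$ act on $(0,1)$-forms. We have $\langle i\,d\dot a,\omega\rangle=-2\re\db^*\dot a^{0,1}$ and $d^*\dot a=2i\operatorname{Im}\db^*\dot a^{0,1}$. After its components are multiplied by non-zero constants, $\cL_{\vac}$ is therefore the sum of
\[
(w,\dot\psi)\longmapsto\big(Pw-\sqrt r\,\dot\psi,\ P^*\dot\psi+\sqrt r\,w\big)
\]
and a Nijenhuis term bounded by $z|w|$. In the squared $L^2$ norm of the displayed expression the cross terms cancel, so the norm is at least $\sqrt r\,\|(w,\dot\psi)\|_{L^2}$. The same holds for the adjoint. Invertibility for large $r_0$ follows from these bounds and the uniform elliptic estimates.

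The coefficients of $\cL_x-\cL_{\vac}$ tend to zero at infinity, so $\cL_x$ is Fredholm. By excision \cite[Section 7.1]{DK}, the difference $\ind\cL_x-\ind\cL_{\vac}$ can be computed on the double of a large compact domain. It is the change in the real index of the Dirac operator under twisting by $L$, which is $e\cdot e-K\cdot e$. This is even because $K$ is characteristic.
\end{proof}

\begin{lem}\label{lem_UC}
If $\xi\in\ker\cL_x^*$, and the self-dual component of $\xi$ vanishes on a non-empty open set $U$, then $\xi=0$.
\end{lem}

\begin{proof}
Pairing with infinitesimal gauge transformations shows that the gauge fixing component of $\xi$ is zero. Pairing with variations of $a$ supported in $U$ shows that the spinor component vanishes wherever $\psi\ne0$ in $U$. That set is dense in $U$, by unique continuation for $D_A$. So $\xi=0$ on $U$. The operator $\cL_x^*$ is of Dirac type, and unique continuation gives $\xi=0$.
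\end{proof}

\section{Compactness}
This section describes how a sequence of solutions can fail to converge. The parameter $r$ is fixed.

\subsection{Solutions on limit manifolds}
As in \cite{Z}, we follow solutions to infinity by moving the base point. A \emph{limit} of $M$ is a smooth pointed Cheeger-Gromov limit $(N,p)$ of $(M,\omega,J,p_n)$ for some sequence of points $p_n$. Every limit is open and obeys the same bounds as $M$, so Section \ref{sec_SW} applies to it with the same constants. Every sequence of limits has a subsequence converging to a limit. Forms $\eta_n$ with $\|\eta_n\|\le1$ on these manifolds subconverge locally in $C^2$ to a form of norm at most $1$. In particular we can speak of limits $(N,\eta_N)$ of $(M,\eta)$.

\begin{lem}\label{lem_local}
Fix an upper bound for $|\psi|$.
\begin{enumerate}
\item Consider a sequence of solutions of \eqref{SW} on pointed limits of $M$, or of a bounded family of modifications, with $\|F_a\|_{L^2}$ bounded. Up to bundle isomorphisms, a subsequence converges locally in $C^3$ to a solution on the limit.
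\item There is $\hbar>0$ with the following property. If $x$ solves \eqref{SW} on $B_p(1)$ and $\int_{B_p(1)}\cE<\hbar$, then $|\alpha|^2>\frac12$ on $B_p(\frac12)$, and in the gauge $\alpha>0$ we have
\[
\|x-\vac\|^2_{C^3(B_p(1/2))}\le C\int_{B_p(1)}\cE .
\]
\end{enumerate}
\end{lem}

\begin{proof}
In Coulomb gauge on a unit ball, $a$ is bounded in $L^2_1$. Since $\psi$ is bounded, elliptic bootstrapping gives interior $L^p_4$ bounds for all finite $p$. The transition functions between these gauges are then bounded too, and (1) follows by a diagonal argument.

A solution with $\cE=0$ is gauge equivalent to the vacuum. By (1), if $\hbar$ is small then $|\alpha|^2>\frac12$ on $B_p(\frac34)$, so the perturbation vanishes there. In Coulomb gauge we have $\|a\|_{L^2_1}\le C\|F_a\|_{L^2}$, and hence $\|d\alpha\|^2_{L^2}\le C\int\cE$. After a constant gauge transformation, the Poincar\'e inequality gives $\|x-\vac\|^2_{L^2}\le C\int\cE$. The difference $x-\vac$ solves a homogeneous linear elliptic system whose coefficients have bounded derivatives in the interior. This gives the estimate in $C^4$, and hence in $C^3$ after passing to the gauge $\alpha>0$.
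\end{proof}

\begin{lem}\label{lem_finite}
Let $x$ be a solution of \eqref{SW} on a limit of $M$, for an arbitrary line bundle, with $\psi$ bounded and $\int\cE<\infty$. Then $x$ is isomorphic to an element of $\cC(e)$, where $e=e(x)$ is the Euler class of $L$ relative to $\alpha$. If $x$ is not isomorphic to the vacuum, then $\omega\cdot e>0$, and in particular $\alpha$ has a zero. The first assertion also holds for \eqref{SWmod}.
\end{lem}

\begin{proof}
Lemma \ref{lem_local}(2) applies outside a compact set. Trivialize $L$ there by $\alpha$, and sum the estimate over a cover by balls of bounded multiplicity. This proves the first assertion. By \eqref{eq_energy} and \eqref{eq_pert}, we have $\frac14\int\cE^+\le2\pi\,\omega\cdot e$. If $\cE^+$ vanishes identically, then $\beta=0$ and $\alpha$ is a parallel unit section.
\end{proof}

From now on, a \emph{monopole} means a solution of \eqref{SW} in some $\cC(e)$ that is not equivalent to the vacuum. Its \emph{energy} is $\int\cE$, and its \emph{core} is the compact set $\{|\alpha|^2\le\frac12\}$. The core is non-empty, so the energy is at least $\hbar$. For a solution of \eqref{SWmod}, we define the core in the same way inside $M-\Omega$.

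\subsection{Energy bound and exponential decay}
The use of \eqref{eq_FF} in the next proof follows \cite{KM,Z}.

\begin{lem}\label{lem_bound}
Fix $e$ and a bounded family of modifications. Then $\|F_a\|_{L^2}$ and $\int_{M-\Omega}\cE$ are bounded on the set of solutions in $\cC(e)$, independently of $\eta$.
\end{lem}

\begin{proof}
Let $\chi$ be a cut-off function that vanishes near $\Omega$ and equals $1$ outside a compact set $\Omega'$. Apply \eqref{eq_energy} to $(a,\chi\psi)$, using the unmodified metric. The Dirac term is bounded. Outside $\Omega'$, the curvature term is handled by \eqref{eq_pert}. On $\Omega'$, the term $r^{-1}|F_a^+|^2$ occurs on both sides. Cancelling it leaves $-2\langle F_a^+,q(\chi\psi)\rangle+r|q(\chi\psi)|^2$ on the right, which equals $-\langle iF_a,\omega\rangle+r/2$ on $\Omega$. Therefore
\begin{equation}\label{eq_outer}
\frac14\int_{M-\Omega'}\cE^+\le C+C\|F_a\|_{L^2(\Omega'-\Omega)}-\int_\Omega iF_a\wedge\omega .
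\end{equation}
Here $C$ depends on the modification only through $\Omega$ and the bound for $|\psi|$.

Now use \eqref{eq_FF} for the metric $g'$. The equations bound $F_a^+$ pointwise on $\Omega'$, so \eqref{eq_outer} gives $\|F_a\|^2_{L^2}\le C+C\|F_a\|_{L^2}$. This bounds $\|F_a\|_{L^2}$, and hence the energy outside $\Omega'$. The energy on $\Omega'-\Omega$ is bounded by Lemma \ref{lem_local}(1).
\end{proof}

\begin{lem}\label{lem_decay}
Let $x_n\in\cC(e)$ be solutions for a bounded family of modifications, with cores in a fixed compact set. Then a subsequence converges in $\cC(e)$ up to gauge.
\end{lem}

\begin{proof}
Choose $o$ and $R_0$ so that $\Omega$ and the cores lie in $B_o(R_0)$. Let $x=x_n$, and put $I(R)=\int_{M-B_o(R)}\cE$ for $R\ge R_0$. Outside $B_o(R_0)$ use the gauge $\alpha>0$. There $|\nabla_a\alpha|^2\ge|a|^2/2$, so $|x-\vac|^2\le C\cE$ pointwise.

Let $\chi$ vanish on $B_o(R)$ and equal $1$ outside $B_o(R+1)$, with $|d\chi|\le2$. The configuration $\vac+\chi(x-\vac)$ lies in $\cC(0)$. It solves \eqref{SW} with $\eta=0$, apart from an error on $B_o(R+1)-B_o(R)$ that is bounded by $C|x-\vac|$. Lemma \ref{lem_energy} gives
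\[
I(R+1)\le C\big(I(R)-I(R+1)\big).
\]
Thus $I(R)$ decays exponentially, uniformly in $n$. By Lemma \ref{lem_local}(2), so does the $L^2_3$ norm of $x_n-\vac$ outside $B_o(R)$. The local convergence in Lemma \ref{lem_local}(1) is therefore global.
\end{proof}

\subsection{Decomposition of a sequence}
\begin{prop}\label{prop_decomp}
Let $x_n$ be monopoles of energy at most $\Lambda$ on limits $N_n$ of $M$, with perturbations $\eta_n$. After passing to a subsequence, there are points $p_n^1,\dots,p_n^k$ in the core of $x_n$ with the following properties. Their mutual distances tend to infinity, the core stays within a bounded distance of them, and the pointed limit of $x_n$ at $p_n^j$ is a monopole $x^j$. Moreover:
\begin{enumerate}
\item the energies of the $x^j$ add up to at most $\Lambda$;
\item $\ind x_n=\sum_j\ind x^j$ for large $n$, and $\omega\cdot e(x_n)\to\sum_j\omega\cdot e(x^j)$;
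\item if every $x^j$ is regular, then $x_n$ is regular for large $n$.
\end{enumerate}
There is a similar decomposition, with $k\ge0$, for solutions $x_n\in\cC(e)$ of a bounded family of modifications. It has one more, constant, base point $p^0$, at which the limit is a solution $x^0$ of the limiting modified equations on $M$. Statement (2) then holds with $x^0$ included.
\end{prop}

\begin{proof}
By Lemma \ref{lem_local}(2), a $2$-separated subset of the core has at most $\Lambda/\hbar$ points. Take a maximal one, pass to a subsequence along which each mutual distance is bounded or tends to infinity, and keep one point from each cluster. The limits exist by Lemma \ref{lem_local}(1), satisfy (1) by Fatou's lemma, and are monopoles by Lemma \ref{lem_finite}.

Choose $R$ so that the cores lie in the balls $B_{p_n^j}(R)$. The class $e(x_n)$ is the sum of the relative Euler classes of $\alpha_n$ on these disjoint balls. For large $n$, the embeddings that define the convergence carry $e(x^j)$ to the $j$-th of these classes. They preserve intersection numbers and canonical classes, and they preserve $\omega$ in the limit. This proves (2). The same argument applies to modifications, with $\Omega$ placed in the ball about $p^0$.

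To prove (3), suppose $\cL_{x_n}^*\xi_n=0$ and $\|\xi_n\|_{L^2}=1$ along a subsequence. Consider a limit of $x_n$ based at points whose distance from all the $p_n^j$ tends to infinity. Its section $\alpha$ has no zero, so it is the vacuum by Lemma \ref{lem_finite}. Hence, given $\epsilon>0$, we can enlarge $R$ so that for large $n$ we have $|x_n-\vac|<\epsilon$ outside the balls of radius $R$, in the gauge $\alpha_n>0$.

Let $U_n$ be the union of the balls of radius $R+1$. Let $\chi_n$ vanish on the balls of radius $R$ and equal $1$ outside $U_n$, with $|d\chi_n|\le2$. By Lemma \ref{lem_fredholm},
\[
\|\chi_n\xi_n\|_{L^2}\le C\|\cL_{\vac}^*(\chi_n\xi_n)\|_{L^2}\le C\epsilon\|\chi_n\xi_n\|_{L^2}+C\|\xi_n\|_{L^2(U_n)} .
\]
For small $\epsilon$, this bounds $\|\xi_n\|_{L^2(U_n)}$ from below. By elliptic estimates, $\xi_n$ subconverges near some $p_n^j$ to a non-zero $L^2$ element of $\ker\cL_{x^j}^*$. So $x^j$ is not regular.
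\end{proof}

\section{Uniform transversality}\label{sec_trans}
This section constructs a perturbation that is generic on all limits of $M$ simultaneously. There may be uncountably many limits, so the Sard-Smale theorem alone does not suffice. We combine it with the coloring scheme that Donaldson \cite{D} introduced to globalize estimated transversality.

\begin{defn}
A monopole is \emph{bad} if it has index at most $0$ and is not regular. A form $\eta$ on $M$ is \emph{$\Lambda$-generic} if no limit of $(M,\eta)$ carries a bad monopole of energy at most $\Lambda$.
\end{defn}

Notice that every monopole of negative index is bad.

\begin{prop}\label{prop_generic}
For all $\Lambda$ and $c\in(0,1)$, there is a $\Lambda$-generic $\eta$ with $\|\eta\|<c$.
\end{prop}

\begin{proof}
The statement is trivial for $\Lambda<\hbar$. By induction, we may assume that there is a $(\Lambda-\hbar)$-generic form $\eta_0$ with $\|\eta_0\|<c$. In this proof all monopoles have energy at most $\Lambda$.

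For small $\epsilon>0$, let $\cY(\epsilon)$ be the set of isomorphism classes of triples $(N,\eta',p)$ such that $\|\eta'-\eta_N\|\le\epsilon$ for some pointed limit $(N,\eta_N,p)$ of $(M,\eta_0)$. With the topology of pointed convergence, this is a compact metrizable space.

\smallskip\noindent{\bf Step 1: Bad monopoles are localized.}
We claim that there are $\epsilon,D>0$, with $\|\eta_0\|+2\epsilon<c$, such that every bad monopole on a member of $\cY(2\epsilon)$ has a core of diameter at most $D$.

Otherwise there are bad monopoles $x_n$ with $\epsilon_n\to0$ and with diameters tending to infinity. Proposition \ref{prop_decomp} gives $k\ge2$ monopoles $x^j$ on limits of $(M,\eta_0)$. Each has energy at most $\Lambda-\hbar$, so none is bad. Their indices are thus non-negative, and the sum is at most $0$. Hence they all have index $0$ and are regular. But then $x_n$ is regular for large $n$, a contradiction.

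\smallskip\noindent{\bf Step 2: A closed, local condition.}
Let $\mathcal{B}\subset\cY(2\epsilon)$ consist of the triples that carry a bad monopole whose core meets the closed unit ball about $p$. Such a core lies in $B_p(D+2)$. The set $\mathcal{B}$ is closed, by Proposition \ref{prop_decomp} with $k=1$.

The equations and their linearization at a monopole involve $\eta'$ only on the core. Therefore, if $(N,\eta',p)$ and $(N,\eta'',p)$ lie in $\cY(2\epsilon)$ and $\eta'=\eta''$ on $B_p(D+2)$, then both or neither belong to $\mathcal{B}$.

If $\mathcal{B}$ is empty then $\eta_0$ is $\Lambda$-generic. So assume it is non-empty, and fix a metric on $\cY(2\epsilon)$.

\smallskip\noindent{\bf Step 3: Perturbation near one point.}
Let $(N,\eta',p)\in\cY(\epsilon)$. We claim that there are arbitrarily small $C^3$ forms $\zeta$, vanishing outside $B_p(D+2)$, such that $(N,\eta'+\zeta,p)\notin\mathcal{B}$.

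Consider the pairs $(\zeta,x)$ in which $x$ is a monopole for $\eta'+\zeta$ with $|\alpha|^2<\frac12$ somewhere in $B_p(D+2)$. Varying $\zeta$ changes the equations by $b(|\alpha|^2)\dot\zeta$. By Lemma \ref{lem_UC}, the space of such pairs is cut out transversely. There are countably many classes $e$, so for generic $\zeta$ all these monopoles are regular. Every monopole whose core lies in $B_p(D+2)$ is among them, because its section $\alpha$ has a zero. This proves the claim.

\smallskip\noindent{\bf Step 4: A uniform margin.}
For every $\gamma\in(0,\epsilon/2)$ there is $\delta\in(0,\gamma]$ with the following property. Given $p\in M$ and a form $\eta'$ on $M$ with $\|\eta'-\eta_0\|\le\epsilon$, there is $\zeta$ supported in $B_p(D+3)$, with $\|\zeta\|\le\gamma$, such that
\begin{equation}\label{eq_margin}
\dist\big((M,\eta'+\zeta+\zeta',p),\mathcal{B}\big)\ge\delta\qquad\text{whenever }\|\zeta'\|\le\delta .
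\end{equation}

Suppose this fails for $(\eta_n',p_n)$ and $\delta_n\to0$. We may assume that $(M,\eta_n',p_n)$ converges to some $(N,\eta',p)\in\cY(\epsilon)$. Take $\zeta$ from Step 3 with $\|\zeta\|<\gamma/2$. Transplant it to $M$ by the embeddings that define the convergence, and let $\zeta_n$ be the self-dual part of the result. For large $n$, the form $\zeta_n$ is an allowed choice. So there is $\zeta_n'$ with $\|\zeta_n'\|\le\delta_n$ for which $(M,\eta_n'+\zeta_n+\zeta_n',p_n)$ is within $\delta_n$ of $\mathcal{B}$. These triples converge to $(N,\eta'+\zeta,p)\notin\mathcal{B}$, which contradicts Step 2.

\smallskip\noindent{\bf Step 5: Globalization.}
Let $\Pi$ be a maximal $1$-separated subset of $M$. By bounded geometry, a ball of radius $2D+6$ contains a bounded number of its points. Hence $\Pi$ is a finite disjoint union of $(2D+6)$-separated sets $\Pi_1,\dots,\Pi_l$.

Put $\gamma_1=\epsilon/4$. Inductively, let $\delta_i$ be given by Step 4 for $\gamma_i$, and put $\gamma_{i+1}=\delta_i/2$. Then $\sum_i\gamma_i\le\epsilon/2$ and $\sum_{j>i}\gamma_j\le\delta_i$. Define
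\[
\eta_i=\eta_{i-1}+\sum_{p\in\Pi_i}\zeta_p ,
\]
where $\zeta_p$ is given by Step 4 for $(\gamma_i,\eta_{i-1},p)$. The supports are disjoint, so $\|\eta_i-\eta_{i-1}\|\le\gamma_i$. Let $\eta=\eta_l$.

For $p\in\Pi_i$, the form $\eta$ agrees on $B_p(D+2)$ with $\eta^p=\eta_{i-1}+\zeta_p+(\eta-\eta_i)$. By \eqref{eq_margin}, the triple $(M,\eta^p,p)$ has distance at least $\delta_l$ from $\mathcal{B}$. So does every limit of such triples. By the locality in Step 2, no limit of $(M,\eta,p_n)$ with $p_n\in\Pi$ belongs to $\mathcal{B}$. Every point in a limit of $(M,\eta)$ is within distance $1$ of a limit of points of $\Pi$. Hence $\eta$ is $\Lambda$-generic.
\end{proof}

\section{Existence of monopoles and holomorphic curves}\label{sec_existence}
This section shows that the vacuum can be continued through any modification, and then lets $r$ tend to infinity.

\subsection{Non-vanishing}
\begin{thm}\label{thm_nonvanishing}
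Let $r>r_0$ and $\delta\in(0,1)$. Let $(\Omega,g',\mu)$ be a smooth modification, and let $U\subset\Omega$ be a ball on which $g'=g$. Then there are a form $\eta$ vanishing on $\Omega$ with $\|\eta\|\le1$, and a form $\nu$ supported in $U$ with $\|\nu\|<\delta$, such that the equations \eqref{SWmod} for $(g',\mu+\nu,\eta)$ have a solution in $\cC(0)$.
\end{thm}

\begin{proof}
Choose a smooth path of modifications $(\Omega,g_t,\mu_t)$, $t\in[0,2]$, with $g_t=g$ on $U$. We require it to give \eqref{SW} at $t=0$ and to equal $(g',\mu)$ for $t\ge1$. Let $\Lambda$ be the energy bound of Lemma \ref{lem_bound} for $e=0$ and all $(g_t,\mu_t+\nu)$ with $\|\nu\|\le1$.

Take a small $\Lambda$-generic form and cut it off near $\Omega$ to obtain $\eta$. This does not change its limits at infinity. By Lemma \ref{lem_UC} and the Sard-Smale theorem, there is a smooth path $\nu_t$ supported in $U$, with $\nu_0=0$ and $\|\nu_t\|<\delta$, such that the parametrized moduli spaces for $(g_t,\mu_t+\nu_t,\eta)$ over $t\in(0,2)$ are cut out transversely, for every class $e$. In particular every solution with $t\in(0,2)$ has index at least $-1$. Since the index is even, it is at least $0$.

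At $t=0$ the only solution in $\cC(0)$ is the vacuum, and it is regular, by Lemmas \ref{lem_finite} and \ref{lem_fredholm}. The parametrized moduli space for $e=0$ over $[0,2)$ is thus a $1$-manifold with exactly one boundary point. The component of that point is a half-line $(t(s),x(s))$, $s\ge0$. If $t(s)=1$ for some $s$, we are done. Suppose instead that $t(s)<1$ for all $s$.

The half-line is not compact. By Lemma \ref{lem_decay}, there are parameters $s_n$ and points $p_n\to\infty$ with $p_n$ in the core of $x(s_n)$. Pass to a subsequence so that $(M,\eta,p_n)$ converges to a limit $(N,\eta_N,p)$. This limit is fixed for the rest of the proof.

Let $c\in(\frac12,1)$. The number $|\alpha(p_n)|^2$ depends continuously on $s$, equals $1$ at $s=0$, and is at most $\frac12$ at $s=s_n$. So it equals $c$ at some $s_n'$. Apply Proposition \ref{prop_decomp} to $x(s_n')$, along a subsequence on which $t(s_n')\to t_\infty\in[0,1]$. We obtain a solution $x^0$ at the parameter $t_\infty$, and monopoles $x^1,\dots,x^k$ of energy at most $\Lambda$ on limits of $(M,\eta)$ at infinity.

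The limit of $x(s_n')$ based at $p_n$ is a solution $y_c$ on $(N,\eta_N)$ with $|\alpha(p)|^2=c$. It is not the vacuum, so its section $\alpha$ has a zero. Thus $p_n$ stays a bounded distance from the core, and $y_c$ is one of $x^1,\dots,x^k$, up to the choice of base point. In particular $k\ge1$, and
\[
\omega\cdot e(x^0)=-\sum_{j\ge1}\omega\cdot e(x^j)<0 .
\]
By Lemma \ref{lem_finite}, this rules out $t_\infty=0$. Hence $\ind x^0\ge0$. The other indices are non-negative by $\Lambda$-genericity, and all the indices add up to $0$. Therefore $y_c$ has index $0$, and it is regular by $\Lambda$-genericity.

We have found uncountably many inequivalent regular monopoles $y_c$ of index $0$ on $(N,\eta_N)$. But such monopoles are isolated points of countably many second countable moduli spaces. This is a contradiction.
\end{proof}

\subsection{The limit \texorpdfstring{$r\to\infty$}{of large r}}
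On a closed manifold, the convergence of monopoles to holomorphic curves is Taubes' theorem \cite{T96}. We need only convergence as currents, but on an open manifold and with our perturbation present. We derive it from the following two results.

For a section $u$ of a Hermitian line bundle with connection $a$, define the closed real 2-form
\[
\cJ(u,a)=iF_a+d\re\langle\nabla_au,iu\rangle=(1-|u|^2)\,iF_a+i\nabla_au\wedge\overline{\nabla_au} .
\]

\begin{thm*}[{Parise-Pigati-Stern \cite[Theorem 1.2(i)]{PPS}}]
Let $(u_r,a_r)$, with $r\to\infty$, be smooth pairs on a Hermitian line bundle over a closed oriented Riemannian manifold. Suppose that $|u_r|\le1$, and that
\[
\int\Big(|\nabla_{a_r}u_r|^2+r^{-1}|F_{a_r}|^2+\frac r4(1-|u_r|^2)^2\Big)
\]
is bounded. Then a subsequence of $\cJ(u_r,a_r)/2\pi$ converges as currents to an integral cycle of codimension two.
\end{thm*}

\begin{thm*}[Rivi\`ere-Tian \cite{RT}; see also \cite{Ch}]
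Let $J$ be compatible with a symplectic form. A two-dimensional locally integral cycle whose tangent planes are almost everywhere positively oriented complex lines is a $J$-holomorphic curve, with isolated singularities and positive integer multiplicities.
\end{thm*}

\begin{proof}[Proof of Theorem \ref{thm_curves}]
Choose an $\omega'$-compatible $J'$ that equals $J$ outside a compact set. The equations \eqref{SW} for $(\omega,J)$ are a modification of those for $(\omega',J')$. Apply Theorem \ref{thm_nonvanishing} to $(M,\omega',J')$, with $\Omega$ and $U$ fixed. For all large $r$ and all $\delta$ we obtain, in the notation of $(M,\omega,J)$, a configuration in $\cC(e)$ with
\[
D_A\psi=0,\qquad F_a^+=rq+\zeta,\qquad\zeta=b(|\alpha|^2)\eta+\nu .
\]
The two terms of $\zeta$ are never non-zero at the same point. By \eqref{eq_energy} and \eqref{eq_pert},
\begin{equation}\label{eq_final}
\frac14\int\cE^+\le2\pi\,\omega\cdot e+r^{-1}\|\nu\|_{L^2}^2 .
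\end{equation}
With \eqref{eq_FF} and \eqref{eq_pert}, this bounds $\int\cE$ and $\|\zeta\|_{L^2}$ independently of $r$ and $\delta$.

To prove (1), suppose that $e\ne0$ and $\omega\cdot e\le0$. Fix $r$ and let $\delta\to0$. Since $e\neq0$, each $\alpha$ has a zero, and we take a limit based at these zeros using Lemma \ref{lem_local}(1). By \eqref{eq_final} the limit has $\cE^+=0$, so $|\alpha|=1$ everywhere. This is impossible at the base point.

To prove (2), let $r\to\infty$. By \eqref{eq_q}, both $\beta$ and $1-|\alpha|^2$ have $L^2$ norm $O(r^{-1/2})$. Take the inner product of the Dirac equation with $\db_a\alpha$, integrate by parts, and substitute $F_a^{0,2}=r\bar\alpha\beta+\zeta^{0,2}$. This gives
\begin{equation}\label{eq_small}
\|\db_a\alpha\|_{L^2}^2+r\|\alpha\beta\|_{L^2}^2\le z\big(\|\nabla_a\alpha\|_{L^2}+\|\zeta\|_{L^2}\big)\|\beta\|_{L^2}\longrightarrow0 .
\end{equation}
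Let $\cJ_r=\cJ(\alpha,a)$. We have $|\cJ_r|\le z\cE$, so these forms are bounded in $L^1$. The equations also give
\begin{align*}
\langle\cJ_r,\omega\rangle&\ge-r|\alpha|^2|\beta|^2-|\db_a\alpha|^2-z|\zeta|\,\big|1-|\alpha|^2\big|,\\
|\cJ_r^{0,2}|&\le\big|1-|\alpha|^2\big|\,\big(r|\alpha||\beta|+|\zeta|\big)+z|\partial_a\alpha||\db_a\alpha| .
\end{align*}
By \eqref{eq_small}, both right-hand sides tend to zero in $L^1$. A subsequence of $\cJ_r/2\pi$ therefore converges to a closed current $\Gamma$ of finite mass and of type $(1,1)$, for which $\Gamma\wedge\omega$ is a non-negative measure.

We next show that $\Gamma$ is locally integral. Let $W\subset M$ be a smooth compact domain. Divide $\alpha$ by $\sup|\alpha|$, which is $1+O(1/r)$ by \eqref{eq_C0}. This keeps the energy on $W$ bounded and does not change the limit of $\cJ_r$. Put $a$ in temporal gauge on a collar of $\partial W$, reflect the pair to the double of $W$, and smooth it near the seam. The theorem of Parise, Pigati and Stern applies on the double, and shows that $\Gamma$ is integral in the interior of $W$.

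The tangent planes of $\Gamma$ are thus represented by simple 2-vectors of type $(1,1)$ on which $\omega$ is non-negative. These are positively oriented complex lines, so $\Gamma$ is a $J$-holomorphic curve by the theorem of Rivi\`ere and Tian. By monotonicity, every unit ball centered on the curve contains a definite amount of its area. The total area is finite, so the curve is compact. Finally, if $\sigma$ is a compactly supported closed form dual to $y$, then $\int\cJ_r\wedge\sigma=\int iF_a\wedge\sigma=2\pi\,e\cdot y$. Hence $\Gamma\cdot y=e\cdot y$.
\end{proof}

\section{Topological applications}\label{sec_app}

\subsection{Smoothly embedded spheres}
For a bounded $J$, monotonicity bounds the diameter of a closed connected holomorphic curve in terms of its area \cite[Chapter V]{AL}. So the compactness and intersection theory of \cite{MS} apply to curves that meet a fixed compact set.

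A small perturbation of $J$, decaying at infinity with all derivatives, makes every simple curve regular. We call the result \emph{generic}. If $C$ is an irreducible curve of genus $h$ for a generic $J$, then $h-1-K\cdot C\ge0$. The adjunction formula gives $C\cdot C\ge h-1$, with equality only if $C$ is embedded. Thus
\begin{equation}\label{eq_neg}
C\cdot C<0\quad\Longrightarrow\quad C\text{ is an embedded sphere of square }-1 .
\end{equation}
The same holds if $J$ makes a given symplectic sphere of square $-1$ holomorphic and is generic away from it.

The next lemma is the argument of Gromov and McDuff \cite{Gr,McD}.

\begin{lem}\label{lem_fibres}
Let $T\subset M$ be a symplectic sphere of square zero, let $J$ be bounded, and let $p\in M$. Then a stable $J$-holomorphic curve of genus zero in the class $[T]$ passes through $p$. After an arbitrarily small compactly supported perturbation of $J$, it can be taken to be an embedded sphere.
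\end{lem}

\begin{proof}
By the diameter bound, the genus zero Gromov-Witten invariant of $[T]$ with one point constraint is defined. It does not depend on the point or on compactly supported changes of $J$. Change $J$ so that $T$ is holomorphic, and put the point on $T$. By positivity of intersections, $T$ is the only curve to be counted, and it is regular \cite{HLS}. So the invariant is non-zero. For a generic perturbation of $J$ the curves through $p$ are simple spheres, which are embedded by adjunction. Gromov compactness gives the statement for $J$ itself.
\end{proof}

We now produce forms $\omega'$ from smooth spheres. Reflections, and the device of tubing a sphere of square zero to an exceptional sphere, are familiar from the closed case \cite{FS,T96,Li}.

\begin{lem}\label{lem_reflection}
If $v\in H_2(M;\Z)$ is represented by a smoothly embedded sphere of square $-1$, then there is a diffeomorphism $\varphi_v$, supported near that sphere, with
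\[
\frs_{\varphi_v^*\omega}-\frs_\omega=-(K\cdot v)\,v .
\]
\end{lem}

\begin{proof}
A tubular neighborhood of the sphere is the complement of a ball in $\overline{\mathbb{CP}}{}^2$. Isotope complex conjugation to be the identity near that ball, and extend it by the identity. The resulting $\varphi_v$ sends $v$ to $-v$. The difference class $e$ is supported in the neighborhood, so it is a multiple of $v$. Evaluating $-\varphi_v^*K=-K+2e$ on $v$ gives $e\cdot v=K\cdot v$.
\end{proof}

\begin{lem}\label{lem_K}
If $S\subset M$ is a smoothly embedded sphere with $S\cdot S=0$ and $[S]\ne0$, then $K\cdot S\ne0$.
\end{lem}

\begin{proof}
Suppose $K\cdot S=0$, and orient $S$ so that $\omega\cdot S\le0$. Let $(\hat M,\hat\omega)$ be a small blow-up away from $S$, with exceptional sphere $E$. Tubing $E$ to $S$ represents $v=E+S$ by a sphere of square $-1$, and $K\cdot v=K\cdot E=-1$. By Lemma \ref{lem_reflection}, the canonical $\spinc$ structures of $\varphi_v^*\hat\omega$ and $\varphi_E^*\hat\omega$ differ by $v-E=S$. This class is non-zero, and $(\varphi_E^*\hat\omega)\cdot S=\omega\cdot S\le0$. That contradicts Theorem \ref{thm_curves}(1) for $(\hat M,\varphi_E^*\hat\omega)$.
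\end{proof}

\begin{lem}\label{lem_radical}
For $S$ as in Lemma \ref{lem_K}, we have $S\cdot y=0$ for all $y\in H_2(M;\Z)$.
\end{lem}

\begin{proof}
Suppose not. Then some compactly supported closed 2-form has non-zero integral over $S$. Let $V\cong S^2\times D^2$ be a closed tubular neighborhood of $S$. It follows that there are compactly supported closed forms $\sigma$ and $\kappa$ on $M$ that agree on $V$ with $\omega$ and $F_{A_0}$ respectively. Let $\Omega$ be a compact neighborhood of $V$ and of their supports.

For $R>1$, let $g_R$ be a metric equal to $g$ outside $V$, such that $V$ contains a product cylinder $[-R,R]\times S^1\times S^2$ with round spheres parallel to $S$. We take the rest of $V$ to be independent of $R$ up to isometry. Fix $r$, and fix a form $\mu$ that vanishes on $V$ and is unmodified outside $\Omega$. Theorem \ref{thm_nonvanishing}, with $U$ disjoint from $V$, gives a solution in $\cC(0)$ for every $R$. Below, norms refer to $g_R$ and constants are independent of $R$.

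By \eqref{eq_weitz}, we have $|\psi|\le C$. Multiply \eqref{eq_weitz} by a cut-off function that is supported in the cylinder and equals $1$ at distance at least $1$ from its ends, and integrate. Since $s>0$ and $\mu=0$ there, we obtain $\int_V|\psi|^4\le C$. Hence $\|F_A^+\|_{L^2(V)}\le C$.

The closed form $G=F_a+\kappa$ equals $F_A$ on $V$. Because $e=0$, we have
\[
\int_MG\wedge G=\int_M\kappa\wedge\kappa,\qquad\int_\Omega F_a\wedge\omega=\int_{\Omega-V}F_a\wedge(\omega-\sigma).
\]
The second identity and \eqref{eq_outer} give $\int_{M-\Omega'}\cE^+\le C+C\|G\|_{L^2}$. The first then gives
\[
\|G\|_{L^2}^2\le2\|G^+\|_{L^2}^2+C\le C+C\|G\|_{L^2}.
\]
So $\|G\|_{L^2}$ is bounded. However, the integral of $iG$ over each sphere in the cylinder is $-\pi K\cdot S$, which is non-zero by Lemma \ref{lem_K}. Hence $\|G\|_{L^2}^2\ge R/C$, a contradiction for large $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_spheres}]
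(1) If $S\cdot S=d>0$, blow up $d$ points away from $S$ and tube $S$ to the exceptional spheres. The result has square zero and pairs non-trivially with an exceptional sphere. This contradicts Lemma \ref{lem_radical}.

(2) The integer $K\cdot S$ is even and non-zero, so we can orient $S$ to make $k=K\cdot S-1$ positive. Let $(\hat M,\hat\omega)$ be a small blow-up away from $S$, with exceptional sphere $E$. Put $v=E+S$, so that $K\cdot v=k$. Take a bounded $J$ on $\hat M$ that makes $E$ holomorphic and is generic away from $E$. Apply Theorem \ref{thm_curves} with $\omega'=\varphi_v^*\hat\omega$, for which $e=-kv$. By Lemma \ref{lem_radical}, the resulting curve satisfies
\[
\Gamma\cdot y=-k\,E\cdot y\qquad\text{for all }y\in H_2(\hat M;\Z).
\]
Since $\Gamma\cdot E=k>0$, some component $C\ne E$ of $\Gamma$ has $l=C\cdot E\ge1$. Since $\Gamma\cdot C=-kl<0$, positivity of intersections gives $C\cdot C<0$. By \eqref{eq_neg}, $C$ is an embedded sphere of square $-1$.

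Write $\Gamma=mC+m'E+\Gamma'$, where $m\ge1$, $m'\ge0$, and neither $C$ nor $E$ is a component of $\Gamma'$. Pairing with $C+E$ gives
\[
(m+m')(l-1)+\Gamma'\cdot(C+E)=-k(l-1),
\]
which forces $l=1$. So $C$ and $E$ meet transversely and positively in one point. Smoothing that point gives a symplectic sphere of square zero in $\hat M$.

By Lemma \ref{lem_fibres}, an embedded symplectic sphere in the same class passes through any point of $\hat M$, with diameter bounded independently of the point. If the point is far from the blow-up, the sphere lies in $(M,\omega)$.

(3) Take $J$ generic, and apply Theorem \ref{thm_curves} to $\omega'=\varphi_S^*\omega$. Here $e=-(K\cdot S)S$ with $K\cdot S$ odd. Therefore $\Gamma\cdot\Gamma=e\cdot\Gamma=e\cdot e<0$. Some component of $\Gamma$ has negative square, and \eqref{eq_neg} applies.
\end{proof}

\subsection{Uniqueness on \texorpdfstring{$S^2\times\Sigma$}{open ruled surfaces}}
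Once a ruling is known, the remaining difficulty is that Moser's vector fields need not be complete on an open manifold. We will use the theorem of Greene and Shiohama \cite{GS}: two area forms on an open surface are diffeomorphic if they induce the same orientation and give every end infinite area.

\begin{proof}[Proof of Theorem \ref{thm_unique}]
Let $M=S^2\times\Sigma$, let $\omega$ have bounded geometry, and let $J$ be any bounded almost complex structure.

\smallskip\noindent{\bf Step 1: The fibration.}
By Theorem \ref{thm_spheres}, there is a symplectic sphere $T$ of square zero. The class $K$ is even on $H_2(M;\Z)\cong\Z$ and $K\cdot T=-2$, so $T$ is a generator. Its area is therefore the least positive period of $\omega$.

It follows that every stable $J$-curve of genus zero in this class is a simple sphere. These spheres are embedded and pairwise disjoint, and they cover $M$ by Lemma \ref{lem_fibres}. By \cite{HLS}, the normal Cauchy-Riemann operator of each is surjective, and has a two-dimensional kernel whose non-zero elements vanish nowhere. Hence the spheres are the fibres of a smooth bundle $\pi:M\to\Sigma'$ over an open oriented surface.

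This bundle is trivial, so $S^2\times\Sigma'\cong S^2\times\Sigma$. The ends of $\Sigma$ correspond to those of $M$. The genus of $\Sigma$, and the planarity of each end, can be read from the cup product on $H^1_c$ of $M$ and of neighborhoods of that end. The same is true for $\Sigma'$. So $\Sigma'\cong\Sigma$ by the classification of open surfaces \cite{Ri}.

\smallskip\noindent{\bf Step 2: The base has infinite area.}
Given a positive area form $\sigma$ on $\Sigma'$, write the restriction of $\omega$ to the planes $\omega$-orthogonal to the fibres as $h\,\pi^*\sigma$, with $h>0$. On a single fibre, $h$ is a constant multiple of $\omega(w_1,w_2)$, where $w_1,w_2$ is a basis for the kernel of the normal operator.

We claim that the ratio $\max h/\min h$ on a fibre is bounded independently of the fibre. Given a sequence of fibres, take a limit of $M$ based on them and apply Gromov compactness. The limit curve cannot be reducible or multiply covered, because transplanting a component to $M$ would give a smaller positive period. So the fibres converge smoothly to a simple sphere, which is embedded by adjunction. The result of \cite{HLS} applies to this sphere as well. The kernels therefore converge to a kernel that spans the normal plane at every point, and the claim follows.

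Choose $\sigma$ so that $1\le\min h\le2$ on each fibre. Then $1\le h\le C$ on $M$, so the volume of $\pi^{-1}(W)$ is at most $C\int_W\sigma$ for every open $W\subset\Sigma'$. Every end of $M$ has infinite volume, by bounded geometry. Hence every end of $\Sigma'$ has infinite $\sigma$-area.

\smallskip\noindent{\bf Step 3: Enlarging the base.}
An open Riemann surface has a strictly subharmonic exhaustion function. After composing it with a rapidly growing convex function, the associated Liouville field is complete \cite[Chapter 2]{CE} and every end has infinite area. By the theorem of Greene and Shiohama, we obtain a complete vector field $Y$ and an exhaustion function $\rho$ on $\Sigma'$, such that $Y\rho\ge0$ and $\lambda=\iota_Y\sigma$ is a primitive of $\sigma$.

Let $G\ge1$ be any smooth non-decreasing function of $\rho$, and put
\[
\sigma'=d(G\lambda)=(G+YG)\,\sigma\ge G\sigma .
\]
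We claim that $\omega$ is diffeomorphic to $\omega+\pi^*\sigma'$. The forms $\omega+t\pi^*\sigma'$, $t\in[0,1]$, are symplectic. Their Moser vector field is the horizontal lift of $Y$ multiplied by $-G/(h+tG+tYG)$. A trajectory therefore projects into a flow line of $Y$, with a flow parameter $s(t)$ that satisfies $\dot s=-G/(h+tG+tYG)$.

As $t$ increases, $\rho$ does not increase, so the trajectory stays in a compact set. For decreasing $t$, notice that $h\ge1$ implies
\[
\frac{d}{dt}\Big(e^{s}(1+tG)\Big)=e^s\Big((1+tG+tYG)\,\dot s+G\Big)\ge0 .
\]
So $s$ remains bounded, and the trajectory stays in a compact set because $Y$ is complete. The Moser flow is thus defined everywhere in both directions, which proves the claim.

\smallskip\noindent{\bf Step 4: Deformation to a product.}
Choose a trivialization $M\cong S^2\times\Sigma'$ in which $\omega$ restricts to the same area form $\sigma_1$ on all fibres. Then $\omega=\sigma_1+d\vartheta$ for a 1-form $\vartheta$. Consider
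\[
\omega_t=\sigma_1+t\,d\vartheta+\pi^*\sigma',\qquad t\in[0,1].
\]
These forms restrict to $\sigma_1$ on the fibres, and the planes $\omega_t$-orthogonal to the fibres do not depend on $G$. On those planes $\omega_t=(h_t+G+YG)\pi^*\sigma$, with $h_t$ independent of $G$. The horizontal part of the Moser vector field is $(h_t+G+YG)^{-1}$ times a field independent of $G$.

If $G$ grows fast enough, then every $\omega_t$ is symplectic and the derivative of $\rho\circ\pi$ along the Moser field is bounded. The flow is then complete. By Step 3, $\omega$ is diffeomorphic to $\omega_1$, and hence to the product form $\omega_0=\sigma_1+\pi^*\sigma'$.

The last assertion of the theorem follows from the theorem of Greene and Shiohama, since every orientable surface has an orientation-reversing diffeomorphism.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_kahler}]
Running the Ricci flow for a short time \cite{Shi1,Shi2} gives a uniformly equivalent K\"ahler metric whose curvature has bounded derivatives of all orders. Its injectivity radius is positive by \cite{CGT}. So the complex structure of $X$ is bounded for the new K\"ahler form, and Step 1 above applies to it.

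The fibres of $\pi$ are smooth rational curves with trivial normal bundle. By Kodaira's deformation theorem, each has a neighborhood biholomorphic to the product of $\mathbb{CP}^1$ and a disk, and the slices of this product are fibres. Thus $\pi$ is a holomorphic $\mathbb{CP}^1$-bundle over an open Riemann surface. Such a bundle is trivial by the Oka-Grauert principle.
\end{proof}

\end{document}
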